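# Height Inequalities over Arithmetic Function Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finitely generated field of positive transcendence degree over $\mathbb Q$, with Moriwaki's heights. We prove Vojta's general abc inequality for $K$-rational points in every dimension, with the conjectured coefficients, outside the solutions of one algebraic differential equation. On curves we eliminate this equation, at no cost if the curve and divisor come from a number field and at the cost of a factor $2$ otherwise. The points that then remain are governed by the number field case.

---

An *arithmetic function field* is a finitely generated extension of $\mathbb Q$. Moriwaki [2000] developed heights over such fields, and Vojta [2021] proved Roth's theorem for them. Vojta also predicted that the abc conjecture and his own conjectures [Vojta 2011] remain true in this setting. With the notation of Section 1, the general form of the prediction is as follows.

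**Conjecture 0.1.** *Let $X$ be a smooth projective variety over an arithmetic function field $K$ with a big polarization. Let $D$ be a simple normal crossings divisor on $X$, let $A$ be ample, let $r\in\mathbb Z_{>0}$, and let $\epsilon>0$. Then*
$$h_{K_X+D}(P)\le N^{(1)}(D,P)+d(P)+\epsilon\,h_A(P)+O(1)\tag{0.1.1}$$
*for all $P\in X(\overline K)$ of degree at most $r$ outside a proper Zariski-closed subset.*

For number fields, a proof has been announced by OpenAI [2026, Thm. A]. One cannot simply specialize to that case. Given finitely many algebraic numbers, let $\Delta\in\mathbb Z[t]$ be a nonzero polynomial vanishing at all of them. The elements $1+\Delta g\in\mathbb Q(t)$, with $g\in\mathbb Z[t]$, have unbounded height, yet they specialize to $1$ at each of those numbers.

This paper uses the derivations of $K$ instead. The main result is unconditional, and is stated formally as Theorem 3.2.

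**Theorem 0.2.** *Let $K$, $X$, $D$, $A$, and $\epsilon$ be as above, with $K$ not a number field. Then there are a constant $C$ and a nontrivial algebraic differential equation on $X$ such that*
$$h_{K_X+D}(P)\le N^{(1)}(D,P)+C\,d(P)+\epsilon\,h_A(P)+C$$
*for all $P\in X(\overline K)$, of any degree, that do not satisfy the equation.*

For rational points $d(P)=0$, so this is exactly the conjectured inequality. For curves we can dispose of the differential equation.

**Theorem 0.3.** *Assume Conjecture 0.1 for $\mathbb P^1$ over number fields, a special case of the announced theorem. Let $X$ be a smooth projective curve over $K$, let $D$ be a reduced divisor with $\deg(K_X+D)>0$, and let $\epsilon>0$. Then*
$$h_{K_X+D}(P)\le(\kappa+\epsilon)\bigl(N^{(1)}(D,P)+d(P)\bigr)+O(1)$$
*for all $P\notin D$ of bounded degree. Here $\kappa=1$ if $(X,D)$ is defined over a number field contained in $K$, and $\kappa=2$ in general. In particular, the abc conjecture holds over $K$.*

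The assumption is used only for points in finitely many "constant families" (Definition 6.1). For all other points the inequality is unconditional and uniform in the degree.

These results fall short of Conjecture 0.1 in three ways. The exceptional set in Theorem 0.2 need not be Zariski closed, the coefficient of $d(P)$ there is not $1$, and the factor $2$ in Theorem 0.3 should not be needed.

The methods come from Nevanlinna theory and from geometric function fields. The appearance of the canonical class through a law of large numbers for jets of high order is due to Demailly [2011]. The closest earlier result is that of Guo, Hou, and Xie [2026, Thm. 2.1], who show that a dense entire curve on a surface must satisfy a differential equation if it violates the second main theorem. From them we take the idea of making one auxiliary polynomial work for a finite list of bases. They also explain, with credit to OpenAI [2026], why a crossing of $D$ costs only one simple pole. The case $\kappa=1$ of Theorem 0.3 adapts the Mason–Stothers argument, and the case $\kappa=2$ adapts Vojta [1991]. The additional work here concerns the archimedean and vertical places, and the constants, which now have unbounded height.

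The paper is organized as follows. Section 1 fixes notation. Section 2 proves a lemma on the logarithmic derivative for Moriwaki's heights. Section 3 states the main theorem, Section 4 constructs the auxiliary polynomial, and Section 5 completes the proof. Section 6 treats curves.

## §1. Basic Notation and Conventions

We refer to [Vojta 2021] as [V]. Throughout, $K$ is an arithmetic function field of transcendence degree $d\ge1$, with a big polarization $(B;\mathscr M_1,\dots,\mathscr M_d)$.

**Places and heights.** Let $L/K$ be finite, and let $M_L=M_L^\infty\amalg M_L^0$ be its set of places for the induced polarization. For $w\mid v$ let $n_{w/v}$ be as in [V, Prop. 3.11]. We put $|x|_w=\|x\|_w^{1/n_{w/v}}$, and we let $\mu$ be the measure of [V] on $M_L$ multiplied by $n_{w/v}/[L:K]$. Then $|\cdot|_w$ extends $|\cdot|_v$, and $\mu$ pushes forward to the measure on $M_K$. In particular, $\mu_\infty:=\mu(M_L^\infty)$ is independent of $L$.

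The product formula and the height are
$$\int_{M_L}\log|x|_w\,d\mu=0\quad(x\in L^*),\qquad h(x)=\int_{M_L}\log^+|x|_w\,d\mu .$$
The letter $\gamma$ denotes an $M_K$-constant [V, Def. 3.18], regarded as a function on every $M_L$. It may change from line to line.

For $w\in M_L^0$, let $\mathscr O_w$ be the valuation ring, let $\pi_w$ be a uniformizer, and let $\ell_w=-\log|\pi_w|_w$. Places with $\ell_w=0$ contribute to no integral, and we discard them.

**Discriminants.** Let $a_w$ be the order at $w$ of the different of $L/K$, and let
$$d(L)=\int_{M_L^0}a_w\ell_w\,d\mu .$$
The different is transitive in towers. If $e$ is the ramification index of $w\mid v$, then the definition by traces gives
$$e-1\le a_w<e\bigl(1+\operatorname{ord}_v[L_w:K_v]\bigr).\tag{1.1}$$
The rings involved are regular, so the extension is a local complete intersection. Hence the different equals the Kähler different [Kunz 1986, §10].

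**Weil functions.** Let $X$ be a smooth projective variety over $K$ of dimension $n\ge1$, and let $D$ be a simple normal crossings divisor. For $P\in X(\overline K)$ we write $L=K(P)$ and $d(P)=d(L)$. If $\lambda_G$ is a Weil function for a divisor $G$ [V, §3], then $h_G(P)=\int_{M_L}\lambda_{G,w}(P)\,d\mu$ for $P\notin\operatorname{Supp}G$. Heights for ample divisors are taken to be nonnegative. The **truncated counting function** is
$$N^{(1)}(D,P)=\int_{M_L^0}\min\bigl\{\max\{0,\lambda_{D,w}(P)\},\,\ell_w\bigr\}\,d\mu .$$
Omitting the places over a finite subset of $M_K^0$ changes it by $O(1)$.

Fix a finite cover of $X$ by open affines $U$, each with étale coordinates $z_1,\dots,z_n$ in which $D$ is given by $z_1\cdots z_l=0$, where $l\ge0$ depends on $U$. Fix a transcendence basis $x_1,\dots,x_n$ of $K(X)/K$, and write
$$dx_1\wedge\dots\wedge dx_n=g_U\,\frac{dz_1\wedge\dots\wedge dz_n}{z_1\cdots z_l}.$$
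The functions $g_U$ define a divisor $G$ in the class $K_X+D$.

Since $X$ is projective, [V, Lemma 3.23] lets us assign one of the sets $U$ to each pair $(P,w)$, in such a way that $\log|\varphi(P)|_w\le\gamma$ for each $\varphi\in\mathscr O(U)$, with $\gamma$ depending only on $\varphi$. We call this $U$ **adapted** to $(P,w)$. For it we have
$$\bigl|\lambda_{G,w}(P)+\log|g_U(P)|_w\bigr|\le\gamma,\qquad \bigl|\lambda_{D,w}(P)+\log|(z_1\cdots z_l)(P)|_w\bigr|\le\gamma .\tag{1.2}$$

## §2. The Lemma on the Logarithmic Derivative

Throughout this section, $\partial$ is a derivation of $K$, extended to $\overline K$. All constants are independent of $L$.

**Non-archimedean places.** Fix a finite set $T\subseteq M_K^0$ such that every $v\in M_K^0\setminus T$ satisfies $\partial\mathscr O_v\subseteq\mathscr O_v$, and has uniformizer $p$ if its residue characteristic is $p>0$. Any larger finite set will also do. For $v\in T$ choose $b_v\ge1$ with $\pi_v^{b_v}\partial\mathscr O_v\subseteq\mathscr O_v$, and let $b_v=0$ for $v\notin T$. For $w\mid v$ let $c_w=a_w+e_{w/v}b_v$. Then
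$$\int_{M_L^0}c_w\ell_w\,d\mu=d(L)+O(1).$$

**Lemma 2.1.** *We have $\partial\mathscr O_w\subseteq\pi_w^{-c_w}\mathscr O_w$. Hence $\operatorname{ord}_w(\partial x/x)\ge-c_w-1$ for all $x\in L^*$, and $\operatorname{ord}_w(\partial x/x)\ge-c_w$ if $x$ is a unit at $w$.*

*Proof.* Let $\partial'=\pi_v^{b_v}\partial$, and write the integral closure of $\mathscr O_v$ in $L$ as $\mathscr O_v[Y_1,\dots,Y_s]/I$. Apply $\partial'$ to relations $f_1,\dots,f_s\in I$. By Cramer's rule, the product of their Jacobian determinant with each $\partial'Y_i$ is integral. These determinants generate the different, which gives the first assertion. For the second, write $x$ as a unit times a power of $\pi_w$. ∎

**Definition 2.2.** A place $w\in M_L$ is **transversal** if it is non-archimedean, $c_w=0$, and $\partial\pi_w$ is a unit. The set of all other places, including the archimedean ones, is denoted $M_L'$.

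At a transversal place, $\partial$ preserves $\mathscr O_w$. The residue characteristic there is zero, since otherwise a prime number would be a uniformizer. At a non-archimedean place in $M_L'$, either $c_w\ge1$, or $c_w=0$ and $\partial\pi_w\in\pi_w\mathscr O_w$. In both cases
$$\log|\partial x/x|_w\le2c_w\ell_w\qquad\text{for all }x\in L^*.\tag{2.3}$$

**Archimedean places.** Fix a transcendence basis $t_1,\dots,t_d$ of $K/\mathbb Q$, and let $\partial_1,\dots,\partial_d$ be the corresponding partial derivatives. For $x\in L$ let
$$\delta(x)=[L:\mathbb Q(x,t_2,\dots,t_d)]\big/[L:K]$$
if this is finite, and let $\delta(x)=0$ otherwise. The next lemma is a version of [V, Lemma 8.4] that is uniform in $L$.

**Lemma 2.4.** *We have $\delta(x)\ll h(x)+1$.*

*Proof.* Let $\mathscr H$ be $\mathscr O(1)$ on $\mathbb P^1_{\mathbb Z}$ with the Fubini–Study metric. Choose a generically smooth birational model $B_0\to B$ on which each $t_j$ is a morphism to $\mathbb P^1_{\mathbb Z}$. On $B_0$, let $\mathscr N_1$ be the trivial line sheaf with $\|1\|=e^{-1}$, and let $\mathscr N_j=t_j^*\mathscr H$ for $j\ge2$. These are nef. Since $\mathscr M_j$ is big, there is an integer $N_j>0$ such that some positive power of $\mathscr M_j^{\otimes N_j}\otimes\mathscr N_j^\vee$ has a nonzero small section [Moriwaki 2014, Prop. 5.43].

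Pull everything back to a generically smooth model of $L$ over $B_0$ on which $x$ is a morphism. Applying [V, Prop. 1.12b] to one factor at a time gives
$$c_1(x^*\mathscr H)\,c_1(\mathscr N_1)\cdots c_1(\mathscr N_d)\le N_1\cdots N_d\;c_1(x^*\mathscr H)\,c_1(\mathscr M_1)\cdots c_1(\mathscr M_d).$$
By [V, Lemma 1.11], the left-hand side is $[L:K]\delta(x)$, and the intersection number on the right is at most $[L:K](h(x)+\mu_\infty)$. ∎

**Lemma 2.5.** *For all $x\in L^*$,*
$$\int_{M_L^\infty}\log^+|\partial x/x|_w\,d\mu\ll\log(2+h(x)).$$

*Proof.* The derivation $\partial$ is a $K$-linear combination of the $\partial_j$, so we may assume that $\partial=\partial_1$.

Let $\omega$ be the Fubini–Study form, and let $\nu$ be the measure on $M_L^\infty$ given by $t_1^*\omega\wedge\dots\wedge t_d^*\omega$, divided by $[L:K]$. Then $\mu=\rho\nu$, where $\rho$ is pulled back from $B_0(\mathbb C)$. Locally on $B_0(\mathbb C)$, the function $\rho$ is a bounded function divided by the squared modulus of a nonzero holomorphic Jacobian. Since $\mu$ has bounded density there, $\int\log^+\rho\,d\mu$ is finite. It is independent of $L$.

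Let $\sigma$ be the area form on $\mathbb C^*$ with density $|z|^{-2}(1+\log^2|z|)^{-1}$. It has finite mass. Put
$$Q=\frac{|\partial x/x|^2}{1+\log^2|x|}.$$
Integrating $x^*\sigma\wedge t_2^*\omega\wedge\dots\wedge t_d^*\omega$ shows that $\int Q\,(1+|t_1|^2)^2\,d\nu$ is a constant multiple of $\delta(x)$. Therefore $\int(Q/\rho)\,d\mu\ll h(x)+1$ by Lemma 2.4. Also $\int\bigl|\log|x|\bigr|\,d\mu\le2h(x)$. Finally, $\mu$-almost everywhere,
$$2\log^+|\partial x/x|\le\log(1+Q/\rho)+\log^+\rho+2\log\bigl(1+\bigl|\log|x|\bigr|\bigr).$$
Integrate this and use concavity of the logarithm. ∎

**Proposition 2.6.** *For each $j\ge1$ and all $x\in L^*$, we have $h(\partial^jx)\ll h(x)+d(L)+1$ and*
$$\int_{M_L'}\log^+|\partial^jx/x|_w\,d\mu\ll d(L)+\log(2+h(x)).\tag{2.6.1}$$

*Proof.* For $j=1$, (2.6.1) follows from (2.3) and Lemma 2.5. At transversal places $\log^+|\partial x|_w\le2\log^+|x|_w$, so the bound on $h(\partial x)$ follows as well. Induction gives the bound on $h(\partial^jx)$. If $\partial^jx\ne0$, then $\partial^jx/x$ is the product of the logarithmic derivatives of $x,\partial x,\dots,\partial^{j-1}x$, and this gives (2.6.1). ∎

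## §3. The Main Theorem

In Sections 3–5, $\partial$ is a fixed nonzero derivation of $K$.

Let $U_0\subseteq X$ be a nonempty open affine on which $x_1,\dots,x_n$ are étale coordinates. Let $\mathscr R$ be the polynomial ring over $\mathscr O(U_0)$ in variables $x_i^{(j)}$, where $1\le i\le n$ and $j\ge1$. Then $\partial$ extends uniquely to $\mathscr R$ so that $\partial^jx_i=x_i^{(j)}$. Each $P\in U_0(\overline K)$ gives an evaluation map $\mathscr R\to K(P)$ commuting with $\partial$.

**Definition 3.1.** A statement holds for **$\partial$-general** $P$ if there is a nonzero $\Psi\in\mathscr R$ such that it holds for all $P\in U_0(\overline K)$ with $\Psi(P)\ne0$.

Evaluation at such a point extends to $\mathscr R[1/\Psi]$. Thus any finitely many nonzero elements of the fraction field of $\mathscr R$ have well-defined nonzero values at $\partial$-general points.

**Theorem 3.2.** *Let $X$ and $D$ be as in Section 1, let $A$ be ample, and let $\epsilon>0$. Then there is a constant $C$ such that*
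$$h_{K_X+D}(P)\le N^{(1)}(D,P)+C\,d(P)+\epsilon\,h_A(P)+C\tag{3.2.1}$$
*for $\partial$-general $P\in X(\overline K)$.*

If $S\subseteq M_K$ has finite measure, then $m_S(D,P)\le h_D(P)-N^{(1)}(D,P)+O(1)$. This gives the inequality of Vojta's Main Conjecture.

**Corollary 3.3.** *For $\partial$-general $P\in X(K)$, we have $m_S(D,P)+h_{K_X}(P)\le\epsilon\,h_A(P)+O(1)$.*

The following example indicates how few points are excluded.

**Example 3.4.** Let $K=\mathbb Q(t)$ with the polarization $(\mathbb P^1_{\mathbb Z};\mathscr H)$, let $\partial=d/dt$, and let $X=\mathbb P^1$. If $f=f_1/f_2$ with $f_1,f_2\in\mathbb Z[t]$ coprime, then $h(f)=\int\log\max\{|f_1|,|f_2|\}\,\omega$. Hence, for some $c>0$ and all large $H$, at least $\exp(cH^2)$ elements have height at most $H$. By Lemma 2.4 and Mahler's inequality, each of them has degree $O(H)$ and coefficients $\exp(O(H))$.

Only $\exp(O(H\log H))$ of these elements satisfy a given nontrivial polynomial equation $\Psi(t,f,\dots,f^{(k)})=0$. To see this, take $k$ to be the order of $\Psi$, and let $\Psi_1=\partial\Psi/\partial f^{(k)}$. By induction on $\deg\Psi$ we may assume that $\Psi_1(f)\ne0$. There is then an integer $a=O(H)$ at which $f$ is regular and $\Psi_1(f)$ does not vanish. The equation determines $f$ from $a,f(a),\dots,f^{(k)}(a)$, and these are rational numbers of height $O(H\log H)$.

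## §4. The Auxiliary Polynomial

Let $F=K(X)(x_1',\dots,x_n')$, a field of transcendence degree $2n$ over $K$. Let $y_{ij}=x_i^{(j+1)}$ for $j\ge1$, and let $y_j$ be the column vector $(y_{ij})_i$. The polynomial ring $\mathscr S=F[y_{ij}]$ is stable under $\partial$.

**Definition 4.1.** A **chart** is a vector $u\in F^n$ whose Jacobian $J(u)=\det(\partial u_i/\partial x_j')$, taken over $K(X)$, is nonzero.

For a chart $u$, the chain rule gives
$$y_1=E\,\partial u+b,\qquad E\in\mathrm{GL}_n(F),\quad b\in F^n,\quad\det E=J(u)^{-1}.\tag{4.2}$$
Consequently $\mathscr S$ is also the polynomial ring over $F$ in the $\partial^ju_i$, $j\ge1$.

We construct one polynomial whose size, in each of finitely many charts, is nearly bounded by a power of $J(u)^{-1}$.

**Proposition 4.3.** *Let $\mathscr U$ be a finite set of charts. There are a finite set $\Theta\subseteq F^*$ and a constant $C_0$ with the following property. For each $\eta\in(0,1)$ there exist an integer $k$, a real number $M>0$, an $M_K$-constant $\gamma$, and a nonzero $\Phi\in\mathscr S$ such that*
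$$\frac1M\log|\Phi(P)|_w\le-\log|J(u)(P)|_w+C_0\eta\,\theta_w(P)+2n\max_{\substack{1\le i\le n\\1\le j\le k}}\log^+|\partial^ju_i(P)|_w+\gamma\tag{4.3.1}$$
*for $\partial$-general $P$, all $w\in M_L$, and all $u\in\mathscr U$. Here $\theta_w(P)=\max_{\varphi\in\Theta}\bigl|\log|\varphi(P)|_w\bigr|$.*

It is essential that $\Theta$ and $C_0$ do not depend on $\eta$. In this section the constants $C_0,C_1,\dots$ depend only on $\mathscr U$.

**Frames.** Apply Gaussian elimination to the matrix $E$ of (4.2), making all possible choices of nonzero pivots. This gives finitely many factorizations
$$E=E_1\Lambda E_2,\qquad\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n),\qquad\det E_1,\ \det E_2\in\{\pm1\}.$$
A **frame** is a chart in $\mathscr U$ together with one of these factorizations. Given a $\partial$-general $P$ and a place $w$, we can choose at each step a pivot of largest absolute value at $(P,w)$. Thus:

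(4.4) *For each $u\in\mathscr U$, each $\partial$-general $P$, and each $w$, there is a frame over $u$ in which all entries of $E_1(P)$ and $E_2(P)$ have absolute value at most $1$ at $w$.*

For a frame, define new variables by $v_j=E_2\,\partial^ju$ and $\tilde y_j=E_1^{-1}y_j$. For a multi-index $I=(I_{ij})$, let
$$|I|_i=\sum_jI_{ij},\qquad|I|=\sum_i|I|_i,\qquad\operatorname{wt}I=\sum_{i,j}jI_{ij}.$$

For each chart, the restriction of $\partial$ to $F$ has the form $\mathfrak d_0+\sum_i(\partial u_i)\mathfrak d_i$. Here $\mathfrak d_0,\dots,\mathfrak d_n$ are derivations of $F$ that map $K$ into itself. Choose a finitely generated $K$-subalgebra $R\subseteq F$ that contains a transcendence basis of $F/K$ and all entries of $E$, $b$, $E_1^{\pm1}$, $\Lambda$, and $E_2^{-1}$ for all frames. After inverting one element, we may assume that $R$ is stable under all of the finitely many $\mathfrak d_i$.

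Let $\Theta$ be a finite set of nonzero generators of $R$ that includes the transcendence basis and the nonzero entries just listed. Let $R_e$ be the $K$-span of the products of at most $e$ elements of $\Theta$. Then
$$C_1^{-1}(e+1)^{2n}\le\dim_KR_e\le C_1(e+1)^{2n}\qquad\text{for all real }e\ge0.\tag{4.5}$$

**Lemma 4.6.** *There is a constant $C_2$ such that, for every frame and all $i$ and $j$,*
$$\tilde y_{ij}=\lambda_iv_{ij}+\sum_I\alpha_Iv^I.\tag{4.6.1}$$
*Here the sum is over multi-indices with $\operatorname{wt}I\le j$ whose defect $\tau:=|I|-1+2(j-\operatorname{wt}I)$ is positive, and $\alpha_I\in R_{C_2\tau}$.*

*Proof.* Choose $s$ such that $\mathfrak d_iR_e\subseteq R_{e+s}$ for all $e$ and all the $\mathfrak d_i$. Expand $y_j=\partial^{j-1}(E\,\partial u+b)$ in the derivatives of $u$. For $j=1$, the terms of $E\,\partial u$ have defect $0$ and those of $b$ have defect $1$.

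In passing from $j$ to $j+1$, the derivation acts on a term in one of three ways. It may act on the monomial, which leaves the defect unchanged. It may act on the coefficient through $\mathfrak d_0$, which raises the defect by $2$. Or it may act on the coefficient through some $(\partial u_i)\mathfrak d_i$, which raises the defect by $1$. Hence the terms of defect $0$ add up to $E\,\partial^ju$, all terms have weight at most $j$, and a term of defect $\tau$ has coefficient in $R_{1+s\tau}$.

Now substitute $E_2^{-1}v_{j'}$ for each $\partial^{j'}u$, and multiply by $E_1^{-1}$. Since $|I|\le\tau+1$, the lemma holds with $C_2=s+4$. ∎

We next expand a monomial $y^J$ in a frame, by substituting $y_j=E_1\tilde y_j$ and then (4.6.1). The first substitution preserves degree and weight, and defects add in products. A factor of defect $\tau'\ge1$ contains at most $\tau'+1\le2\tau'$ variables. Therefore $y^J$ is a sum of terms
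$$\beta\,\lambda_1^{e_1}\cdots\lambda_n^{e_n}\,\alpha\,v^I,\tag{4.7}$$
where $\beta$ is a product of $|J|$ entries of $E_1$, $\sum e_i\le|J|$, $\operatorname{wt}I\le\operatorname{wt}J$, and
$$\alpha\in R_{C_2\tau},\qquad0\le|I|_i-e_i\le2\tau,\qquad\tau=|I|-|J|+2(\operatorname{wt}J-\operatorname{wt}I).\tag{4.8}$$

**Balanced monomials.** For positive integers $k$ and $m$, let $\mathscr I$ be the set of multi-indices of weight at most $m$ that involve only $j\le k$. If $J\in\mathscr I$, then every $I$ in (4.7) lies in $\mathscr I$. Put
$$q=nk+1,\qquad H_k=1+\frac12+\dots+\frac1k,\qquad M=\frac{mH_k}q.$$
Call $I\in\mathscr I$ **balanced** if $m-\operatorname{wt}I\le\eta M$ and $\bigl||I|_i-M\bigr|\le\eta M$ for all $i$. Let
$$\rho(I)=1+\frac{|I|+m-\operatorname{wt}I}M .$$

**Lemma 4.9.** *For fixed $\eta$,*
$$\lim_{k\to\infty}\limsup_{m\to\infty}\frac1{\#\mathscr I}\sum_{I\text{ not balanced}}\rho(I)^{2n}=0.$$

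*Proof.* Let $T_{ij}=jI_{ij}/m$ and $T_0=1-(\operatorname{wt}I)/m$. As $m\to\infty$, the uniform measure on $\mathscr I$ converges weakly to the uniform measure on the simplex of $q$ nonnegative coordinates with sum $1$. For this limit measure, the coordinates multiplied by $q$ have mean $1$, variance at most $1$, negative covariances, and $r$-th moments at most $r!$.

We have
$$\frac{|I|_i}M=\frac1{H_k}\sum_{j=1}^k\frac{qT_{ij}}j,\qquad\frac{m-\operatorname{wt}I}M=\frac{qT_0}{H_k}.$$
The first quantity has mean $1$ and variance at most $2/H_k^2$. The second has mean $1/H_k$. By the inequalities of Chebyshev and Markov, the closure of the unbalanced region has measure at most
$$\frac{2n}{\eta^2H_k^2}+\frac1{\eta H_k},$$
which tends to $0$ as $k\to\infty$. By Minkowski's inequality, the $L^{4n}$ norm of $\rho$ is at most $1+4n(n+1)$, independently of $k$. The lemma now follows from Cauchy–Schwarz. ∎

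*Proof of Proposition 4.3.* We look for $\Phi$ in the $K$-vector space
$$W=\bigoplus_{J\text{ balanced}}R_{\eta M}\,y^J .$$
We require that, in every frame, the coefficient of every unbalanced $v^I$ in $\Phi$ be zero.

A balanced $J$ has $|J|\le2nM$, and in (4.8) we have $\tau\le|I|+2(m-\operatorname{wt}I)$. So the coefficient of $v^I$ in any element of $W$ lies in $R_{C_3M\rho(I)}$. By (4.5), when $M\ge1$ the number of linear conditions is at most
$$C_4M^{2n}\sum_{I\text{ not balanced}}\rho(I)^{2n}.$$
On the other hand, $\dim W$ is at least $C_1^{-1}(\eta M)^{2n}$ times the number of balanced indices. By Lemma 4.9, if $k$ and then $m$ are sufficiently large, there are more unknowns than conditions. Fix such $k$ and $m$, and fix a nonzero solution $\Phi$.

Now let $P$, $w$, and $u$ be given, and choose a frame as in (4.4). The terms with $I$ unbalanced cancel. Hence $\Phi$ is a finite sum of terms (4.7), each multiplied by an element of $R_{\eta M}$, in which both $I$ and $J$ are balanced. For these terms, (4.8) gives
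$$\tau\le(2n+2)\eta M\qquad\text{and}\qquad|e_i-M|\le(4n+5)\eta M.$$

We estimate each factor at $(P,w)$. First, $|\beta|_w\le1$. Next, since $\lambda_1\cdots\lambda_n=\pm J(u)^{-1}$,
$$\log|\lambda_1^{e_1}\cdots\lambda_n^{e_n}|_w\le-M\log|J(u)|_w+n(4n+5)\eta M\theta_w .$$
A fixed element of $R_e$ has logarithmic absolute value at most $e\theta_w+\gamma$. This applies to $\alpha$ and to the coefficient from $R_{\eta M}$. Finally, $|I|\le2nM$ and the entries of $E_2$ are bounded by $1$, so
$$\log|v^I|_w\le2nM\max_{i,\,j\le k}\log^+|\partial^ju_i|_w+\gamma .$$
Only finitely many terms and frames occur, so one $\gamma$ serves for all of them. Adding the estimates gives (4.3.1), with $C_0=n(4n+5)+(2n+2)C_2+1$. ∎

## §5. Conclusion of the Proof

We first choose the charts. Choose an integer $m_0$ so large that
$$\frac n{m_0}h_D(P)\le\frac\epsilon3h_A(P)+O(1).\tag{5.1}$$
For each open set $U$ of Section 1, let $\xi_i=\partial z_i/z_i$ for $i\le l$, and let $\xi_i=\partial z_i$ for $i>l$. Let $\mathscr U$ consist of the following charts, for all $U$.

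(i) The chart $u=\xi$. Here $J(u)=1/g_U$.

(ii) For each $i\le l$ and each tuple of integers with $1\le m_i\le m_0$, $0\le m_j\le m_i$ for $j\le l$, and $m_j=0$ for $j>l$, the chart
$$u_i=z_i\xi_i^{m_i},\qquad u_j=\xi_j-\frac{m_j}{m_i}\xi_i\quad(j\ne i).$$
Here $J(u)=m_iz_i\xi_i^{m_i-1}/g_U$.

(iii) For each $i\le l$, the chart
$$u_i=1/\xi_i,\qquad u_j=\xi_j/\xi_i\quad(j\ne i).$$
Here $J(u)=-\xi_i^{-n-1}/g_U$.

Enlarge the set $T$ of Section 2 so that the $M_K$-constants in (1.2), and those bounding the coordinates $z_i$, vanish on $M_K^0\setminus T$.

**Lemma 5.2.** *Let $P$ be $\partial$-general and let $w$ be transversal. Then there is a chart $u\in\mathscr U$ such that $\partial^ju_i(P)\in\mathscr O_w$ for all $i$ and $j$, and*
$$-\log|J(u)(P)|_w\le-\lambda_{G,w}(P)+\min\{\lambda_{D,w}(P),\ell_w\}+\frac n{m_0}\lambda_{D,w}(P).$$

*Proof.* Since $\partial$ preserves $\mathscr O_w$, the first assertion only needs to be checked for $j=0$. Let $U$ be adapted to $(P,w)$. We omit $P$ from the notation.

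All $z_j$ are integral at $w$. Put $m_j=\operatorname{ord}_wz_j$ for $1\le j\le l$, and $m_j=0$ for $j>l$. Then
$$\lambda_{G,w}=-\log|g_U|_w,\qquad\lambda_{D,w}=(m_1+\dots+m_l)\ell_w,\qquad\xi_j\in m_j\frac{\partial\pi_w}{\pi_w}+\mathscr O_w .$$
If $m_1,\dots,m_n$ all vanish, use chart (i).

Otherwise choose $i\ge1$ with $m_i$ maximal. The residue characteristic is zero and $\partial\pi_w$ is a unit, so $\operatorname{ord}_w\xi_i=-1$. If $m_i\le m_0$, use chart (ii). Its components are integral, and $m_iz_i\xi_i^{m_i-1}$ has order exactly $1$. Thus $-\log|J(u)|_w=-\lambda_{G,w}+\ell_w$.

If $m_i>m_0$, use chart (iii). Its components are integral, and $-\log|J(u)|_w=-\lambda_{G,w}+(n+1)\ell_w$. In this case $n\ell_w\le(n/m_0)\lambda_{D,w}$. ∎

*Proof of Theorem 3.2.* Let $\Theta$ and $C_0$ be given by Proposition 4.3. Each element of $\Theta$ is a rational expression over $K$ in finitely many elements of $K(X)$ and the $x_i'$. By Proposition 2.6, there is a constant $C_5$ such that
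$$\int_{M_L}\theta_w(P)\,d\mu\le2\sum_{\varphi\in\Theta}h(\varphi(P))\le C_5\bigl(h_A(P)+d(P)+1\bigr)$$
for $\partial$-general $P$. Choose $\eta$ so that $C_0C_5\eta\le\epsilon/3$, and let $k$, $M$, and $\Phi$ be as in Proposition 4.3.

Let $P$ be $\partial$-general, so that in particular $\Phi(P)\ne0$. At transversal places we apply (4.3.1) with the chart of Lemma 5.2. The maximum in (4.3.1) then vanishes.

At $w\in M_L'$ we apply (4.3.1) with chart (i) for an adapted $U$. Then $-\log|J(u)|_w\le-\lambda_{G,w}+\gamma$. For $j\le k$, each $\partial^j\xi_i$ is a polynomial with integer coefficients in $z_i$ and the quotients $\partial^az_i/z_i$, $1\le a\le k+1$. Hence the maximum in (4.3.1) is at most a constant times
$$\sum_U\sum_{i=1}^n\sum_{a=1}^{k+1}\log^+\left|\frac{\partial^az_i(P)}{z_i(P)}\right|_w+\gamma .$$
By (2.6.1), the integral of this over $M_L'$ is $O\bigl(d(P)+\log(2+h_A(P))\bigr)$.

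Now integrate over $M_L$. By the product formula, the left-hand side of (4.3.1) has integral zero. Using (5.1) and the fact that $\lambda_D\ge-\gamma$, we obtain
$$0\le-h_{K_X+D}(P)+N^{(1)}(D,P)+\frac{2\epsilon}3h_A(P)+O\bigl(d(P)+\log(2+h_A(P))\bigr).$$
The logarithmic term is at most $(\epsilon/3)h_A(P)+O(1)$, and (3.2.1) follows. ∎

## §6. Curves

Throughout this section, $X$ is a smooth projective curve over $K$, $D$ is a reduced divisor with $\deg(K_X+D)>0$, $A$ is ample, and $k_0$ is the algebraic closure of $\mathbb Q$ in $K$. Here we use only first derivatives, because equations of first order can be analyzed completely.

**Definition 6.1.** Let $X'$ be a smooth projective curve over $K$, and let $\phi\colon X'\to X$ and $g\colon X'\to\mathbb P^1_K$ be nonconstant $K$-morphisms. The associated **constant family** is the set of points $\phi(P')$, where $P'\in X'(\overline K)$ satisfies $K(P')=K(\phi(P'))$ and $g(P')\in\overline{\mathbb Q}$.

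**Theorem 6.2.** *The following hold for points $P\in(X\setminus D)(\overline K)$ of arbitrary degree.*

(a) *If $(X,D)$ is the base change of a pair $(X_0,D_0)$ over $k_0$, then for all $P\notin X_0(\overline{\mathbb Q})$,*
$$h_{K_X+D}(P)\le N^{(1)}(D,P)+d(P)+O\bigl(\log(2+h_A(P))\bigr).$$

(b) *For each $\epsilon>0$ there are finitely many constant families outside of which*
$$h_{K_X+D}(P)\le(2+\epsilon)\bigl(N^{(1)}(D,P)+d(P)\bigr)+O(1).$$

*Proof.* Finitely many points can always be absorbed into the constants. Write $x=x_1$ and $z=z_1$.

Let $\partial$ be one of $\partial_1,\dots,\partial_d$. Let $\mathscr E$ be the $\mathscr O_X$-submodule of $F$ generated locally by $1$, by the derivatives of regular functions, and by the logarithmic derivatives of functions invertible off $D$. On each $U$ it is free with basis $1,\xi$, and there is an exact sequence
$$0\to\mathscr O_X\to\mathscr E\to\Omega_{X/K}(D)\to0 .$$

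Let $a$ and $N$ be positive integers, and let $\Phi$ be a global section of $\operatorname{Sym}^N\mathscr E\otimes\mathscr O(-aG)$. On $U$ it is $g_U^a$ times a polynomial in $\xi$ of degree at most $N$ with regular coefficients. If $U$ is adapted to $(P,w)$, then
$$\log|\Phi(P)|_w\le-a\lambda_{G,w}(P)+N\log^+|\xi(P)|_w+\gamma .$$
At non-archimedean places, Lemma 2.1 gives
$$\log^+|\xi(P)|_w\le a_w\ell_w+\min\bigl\{\max\{0,\lambda_{D,w}(P)\},\ell_w\bigr\}+\gamma .$$
At archimedean places we use Lemma 2.5. If $\Phi(P)\ne0$, the product formula therefore gives
$$\frac aN\,h_{K_X+D}(P)\le N^{(1)}(D,P)+d(P)+O\bigl(\log(2+h_A(P))\bigr).\tag{6.2.1}$$

In case (a), choose $x$ and all the coordinates $z$ over $k_0$. Then $\partial x=g_U\xi$ on each $U$, so we may take $\Phi=\partial x$ and $a=N=1$. If $P\notin X_0(\overline{\mathbb Q})$, then $x(P)$ is transcendental over $\mathbb Q$, so some $\partial_ix(P)$ is nonzero. This proves (a).

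For (b), Riemann–Roch gives
$$\chi\bigl(\operatorname{Sym}^N\mathscr E\otimes\mathscr O(-aG)\bigr)=(N+1)\bigl((N/2-a)\deg G+\chi(\mathscr O_X)\bigr).$$
Fix a ratio $a/N$ strictly between $1/(2+\epsilon)$ and $1/2$, and take $N$ large. For each $\partial_i$ we obtain a nonzero section $\Phi_i\in K(X)[\partial_ix]$. By (6.2.1), the inequality in (b) holds unless $\Phi_i(P)=0$ for all $i$.

Over a dense open subset of $X$, the equations $\Phi_1(Y_1)=\dots=\Phi_d(Y_d)=0$ define a finite scheme. So all but finitely many of the remaining points $P$ lift to one of finitely many smooth projective covers $\phi\colon X'\to X$, equipped with functions $Y_1,\dots,Y_d\in K(X')$. The lift $P'$ satisfies
$$K(P')=K(P)\qquad\text{and}\qquad\partial_i(x(P'))=Y_i(P')\quad\text{for all }i.$$
We may discard those $X'$ that carry only finitely many such points.

Let $V$ be a smooth projective variety, geometrically integral over a number field, with function field $K(X')$. Consider the nonzero rational form $\alpha=dx-\sum Y_i\,dt_i$ on $V$. All but finitely many of the points $P'$ define prime divisors of $V$ on which $\alpha$ restricts to zero.

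Jouanolou [1978] proved that if a nonzero rational $1$-form $\alpha$ on a complex projective manifold restricts to zero on infinitely many prime divisors, then $\alpha\wedge dg=0$ for some nonconstant rational function $g$. No integrability hypothesis is required. By specializing $g$ to $\overline{\mathbb Q}$ and taking a nonconstant symmetric function of its conjugates, we may assume that $g\in K(X')$.

Thus $dg$ is a nonzero multiple of $\alpha$. Its $dx$-component is nonzero, so $g$ is transcendental over $K$. For all but finitely many $P'$, the differential of $g(P')$ vanishes, so $g(P')\in\overline{\mathbb Q}$. This proves (b). ∎

It remains to treat constant families. The following statement is the case $X=\mathbb P^1$ of [OpenAI 2026, Thm. A], as quoted in [Jeong, Oh, and Park 2026, Thm. 2.2]. The subscript "abs" denotes the usual quantities over number fields, normalized by the degree over $\mathbb Q$.

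(6.3) *For every reduced divisor $E_0$ on $\mathbb P^1_{k_0}$ and every $\epsilon>0$, the inequality*
$$(\deg E_0-2-\epsilon)\,h_{\rm abs}(c)\le N^{(1)}_{\rm abs}(E_0,c)+d_{\rm abs}(k_0(c))+O(1)$$
*holds for all algebraic numbers $c\notin E_0$ of bounded degree.*

**Lemma 6.4.** *Assume (6.3). Let $E$ be a reduced divisor on $\mathbb P^1_K$ containing $\infty$, and let $\epsilon>0$. Then*
$$(\deg E-2-\epsilon)\,h(c)\le N^{(1)}(E,c)+d(K(c))+O(1)$$
*for all $c\in\overline{\mathbb Q}\setminus E$ of bounded degree over $K$.*

*Proof.* Let $k_1=k_0(c)$ and $L=K(c)$, so that $[k_1:k_0]=[L:K]$. Write $E=E_0+E_1$, where $E_0$ is defined over $k_0$ and the points of $E_1$ are transcendental over $\mathbb Q$.

We first compare $L$ with $k_1$. The archimedean places of $L$ over a given embedding of $k_1$ have measure $\mu_\infty/[k_1:\mathbb Q]$; compare [V, (8.3)]. Applying the product formula to a generator of a power of a prime $\mathfrak p$ of $k_1$ then gives
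$$\int_{w\mid\mathfrak p}-\log|y|_w\,d\mu=\mu_\infty\frac{\operatorname{ord}_{\mathfrak p}(y)\log N\mathfrak p}{[k_1:\mathbb Q]}\qquad(y\in k_1^*).$$
In particular, $h(c)=\mu_\infty h_{\rm abs}(c)$.

Outside a fixed finite set of primes, $B$ is smooth over $\mathscr O_{k_0}$ at the generic points of its fibers. At the corresponding places, $\mathscr O_w$ is a localization of $\mathscr O_v\otimes_{\mathscr O_{k_0}}\mathscr O_{k_1}$. It has a uniformizer in $k_1$, and its different is generated by that of $k_1/k_0$. The omitted primes contribute $O(1)$, by (1.1). Hence (6.3), with $\epsilon/2$ in place of $\epsilon$, gives
$$(\deg E_0-2-\epsilon/2)\,h(c)\le N^{(1)}_{\rm vert}(E_0,c)+d(L)+O(1),\tag{6.4.1}$$
where "vert" restricts the count to places of positive residue characteristic.

Now let $f\in K[Z]$ be the monic polynomial defining $E_1$. Choose a $\mathbb Q$-linear combination $\partial$ of $\partial_1,\dots,\partial_d$ that kills no root of $f$, and let $f^\partial$ be obtained by applying $\partial$ to the coefficients. At a root $\beta$ we have $f^\partial(\beta)=-f'(\beta)\,\partial\beta\ne0$, so $f$ and $f^\partial$ are coprime. Since $f^\partial(c)=\partial(f(c))$, it follows that
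$$\lambda_{E_1,w}(c)\le\log^+\left|\frac{\partial(f(c))}{f(c)}\right|_w+\gamma .$$

We integrate this bound. The archimedean places contribute $O(\log(2+h(c)))$, by Lemma 2.5. The places over any fixed finite subset of $M_K^0$ contribute $O(1)$, by Lemma 2.1 and (1.1). If that subset is large enough, then at all other places $\gamma=0$ and $\partial$ preserves $\mathscr O_w$. At such a place the bound is $0$ if the residue characteristic is positive, because $\partial$ kills a uniformizer. It is at most $\ell_w$ if the residue characteristic is zero. Therefore
$$(\deg E_1)\,h(c)\le N^{(1)}_{\rm hor}(E_1,c)+O\bigl(\log(2+h(c))\bigr),\tag{6.4.2}$$
where "hor" restricts the count to places of residue characteristic zero.

The counts in (6.4.1) and (6.4.2) involve disjoint sets of places, so adding the two inequalities proves the lemma. ∎

**Proposition 6.5.** *Assume (6.3). Then (0.1.1) holds for all points $P\notin D$ of bounded degree in a given constant family.*

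*Proof.* If $D\le D_1$ are reduced divisors on a curve, then
$$N^{(1)}(D_1,P)\le N^{(1)}(D,P)+h_{D_1-D}(P)+O(1).$$
So (0.1.1) for $D_1$ implies it for $D$, and we may enlarge the divisor freely.

Let $X'$, $\phi$, $g$, and $P'$ be as in Definition 6.1. Enlarge $D$ to contain the branch points of $\phi$, and let $D'=(\phi^*D)_{\rm red}$. Then $K_{X'}+D'=\phi^*(K_X+D)$. Since $K(P')=K(P)$, it suffices to prove (0.1.1) for $(X',D')$ and $P'$.

Enlarge $D'$ so that $D'=(g^*E)_{\rm red}$, where $E$ is reduced and contains $\infty$ and the branch points of $g$. Then $K_{X'}+D'=g^*(K_{\mathbb P^1}+E)$. Let $c=g(P')$. Transitivity of the different and the lower bound in (1.1), applied to $K(P')/K(c)$, give
$$N^{(1)}(E,c)+d(K(c))\le N^{(1)}(D',P')+d(P')+O(1).$$
The proposition now follows from Lemma 6.4. ∎

*Proof of Theorem 0.3.* If $K$ is a number field, the last paragraph of the preceding proof reduces the assertion to $\mathbb P^1$, where it is assumed. So let $d\ge1$.

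Since $K_X+D$ is ample, the terms $\epsilon\,h_A$ and $O(\log(2+h_A))$ can be moved to the left-hand side. The case $\kappa=2$ then follows from Theorem 6.2(b) and Proposition 6.5.

Suppose that $(X,D)$ comes from $k_0$. Then all but finitely many points of $X_0(\overline{\mathbb Q})$ lie in one constant family, with $\phi$ the identity and $g$ defined over $k_0$. The case $\kappa=1$ thus follows from Theorem 6.2(a) and Proposition 6.5. The abc conjecture is the case $X=\mathbb P^1$, $D=[0]+[1]+[\infty]$. ∎

## References

**Demailly, Jean-Pierre**

2011. Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture. *Pure Appl. Math. Q.* 7, 1165–1207.

**Guo, Bin; Hou, Lei; and Xie, Song-Yan**

2026. A sharp second main theorem for entire curves on surfaces (preprint). arXiv:2612.40979.

**Jeong, Keunyoung; Oh, Gyeongwon; and Park, Junyeong**

2026. Counting elliptic curves over $\mathbb Q$ by conductor (preprint). arXiv:2612.24983.

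**Jouanolou, Jean-Pierre**

1978. Hypersurfaces solutions d'une équation de Pfaff analytique. *Math. Ann.* 232, 239–245.

**Kunz, Ernst**

1986. *Kähler differentials.* Vieweg, Braunschweig.

**Moriwaki, Atsushi**

2000. Arithmetic height functions over finitely generated fields. *Invent. Math.* 140, 101–142.

2014\. *Arakelov geometry.* Translations of Mathematical Monographs 244, American Mathematical Society.

**OpenAI**

2026. Vojta's conjecture and strong Bombieri–Lang (preprint, 11 December 2026).

**Vojta, Paul**

1991\. On algebraic points on curves. *Compositio Math.* 78, 29–36.

2011\. Diophantine approximation and Nevanlinna theory. In: *Arithmetic geometry,* Lecture Notes in Mathematics 2009, Springer, 111–224.

2021\. Roth's theorem over arithmetic function fields. *Algebra Number Theory* 15, 1943–2017.
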